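\documentclass{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb R)}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title{A temporal Central Limit Theorem for typical translation flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth mean zero observables of a typical translation flow satisfy a temporal distributional limit theorem. Typical refers to an arbitrary ergodic $\SL$-invariant probability measure, so almost every direction on every Veech surface is included. Each observable has a cohomology class. If this class is non-zero and has Lyapunov exponent zero, then the ergodic integrals along every orbit, sampled at a random time in $[0,T]$, are asymptotically Gaussian with variance $\sigma^2\log T$. In all other cases there is no temporal limit theorem along any orbit. Thus Beck's temporal Central Limit Theorem, which fails for almost every rotation, holds for almost every parameter when the Kontsevich--Zorich cocycle has zero exponents. The main new ingredient is that the Hodge norm is square integrable on the neutral Oseledets bundle. We deduce this from the boundary behavior of the period matrix on Teichm\"uller disks.
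\end{abstract}

\maketitle

\section{Introduction and results}

This article decides, for typical translation flows and smooth observables, when the ergodic integrals along a single orbit have a limit law (Theorem \ref{main}). In Section \ref{s:def} we formulate the question. In Section \ref{s:hist} we review what is known for rotations, where limit laws exist only for exceptional parameters. The results are stated in Section \ref{s:res}, and Section \ref{s:out} describes the proof.

\subsection{Temporal limits for translation flows}\label{s:def}
Let $X$ be a compact translation surface of genus $g\ge2$ and area one, given by a holomorphic form $\omega=dx_1+i\,dx_2$ with zero set $\Sigma$. Let $\phi_s$ be the upward vertical flow. A point is \emph{regular} if its forward orbit avoids $\Sigma$. We call a real function $f\in C^2(X\setminus\Sigma)$ \emph{smooth} if $f$ and its derivatives of order at most two in the flat coordinates are bounded. We write
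\[
S_T(x)=S_T(f,x)=\int_0^Tf(\phi_sx)\,ds .
\]
Following Dolgopyat and Sarig \cite{DS1}, fix a regular point $x$ and choose $s$ uniformly at random in $[0,T]$. We say that $f$ satisfies a \emph{temporal distributional limit theorem} (temporal DLT) along the orbit of $x$ if there are $A_T\in\R$ and $B_T\to\infty$ such that $(S_s(x)-A_T)/B_T$ converges in law to a non-constant random variable as $T\to\infty$. If the limit is Gaussian, we speak of a \emph{temporal CLT}.

\subsection{Beck's temporal CLT and the typical case}\label{s:hist}
Beck \cite{Be} discovered the temporal CLT for the function $\mathbf 1_{[0,\beta)}-\beta$ over a rotation by a quadratic irrational $\alpha$, with $\beta$ rational. Proofs by renormalization were given in \cite{ADDS,DS1}. Bromberg and Ulcigrai \cite{BU} extended the theorem to all badly approximable $\alpha$ and all $\beta$ which are badly approximable with respect to $\alpha$. For $\beta=1/2$, Dolgopyat and Sarig \cite{DS3} recently showed that the normalization has order $\sqrt{\log n}$, and proved a local theorem. Related results for substitutions with eigenvalues of modulus one are in \cite{BBH,PS}.

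All of these theorems assume that renormalization is periodic or of bounded type, which happens for a null set of parameters. For rotations this cannot be avoided. Dolgopyat and Sarig \cite{DS2}, and then Fr\"uhwirth and Hauke \cite{FH}, showed that no temporal DLT holds for almost every $\alpha$. The reason is that single large partial quotients dominate the fluctuations.

In higher genus, the size of ergodic integrals is governed by the Kontsevich--Zorich cocycle \cite{Zo,Fo1}. For positive exponents, Bufetov \cite{Bu} described their laws when the initial point is random. Temporal limit theorems for interval exchanges and translation flows are put forward as the next step in \cite[Section 1.3]{BU}, and Marmi, Ulcigrai and Yoccoz \cite{MUY} point to observables with zero exponent as natural candidates.

\subsection{Main result and comments}\label{s:res}
Let $\mu$ be an ergodic $\SL$-invariant probability measure on a stratum of area one translation surfaces of genus $g\geq 2$. For $\mu$-a.e.\ $X$, the Kontsevich--Zorich cocycle gives a splitting
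\[
H^1(X;\R)=E^s\oplus E^c\oplus E^u
\]
according to negative, zero and positive Lyapunov exponents. Let $\gamma_{x,T}$ be the orbit segment from $x$ to $\phi_Tx$, closed up by a shortest path.

\begin{thm}\label{main}
For $\mu$-a.e.\ $X$ and every smooth $f$ of mean zero on $X$, there is a unique $c_f\in E^c\oplus E^u$ such that
\begin{equation}\label{class}
\sup_{x,T}|S_T(f,x)-c_f(\gamma_{x,T})|<\infty .
\end{equation}
Moreover, the following trichotomy holds.
\begin{enumerate}
\item[(i)] If $c_f=0$, the ergodic integrals are uniformly bounded, so there is no temporal DLT.
\item[(ii)] If $c_f\in E^c\setminus\{0\}$, there is $\sigma>0$ such that for all $a<b$
\[
\frac1T\Leb\Big\{s\in[0,T]:\frac{S_s(x)-A_T(x)}{\sigma\sqrt{\log T}}\in[a,b]\Big\}\longrightarrow\frac1{\sqrt{2\pi}}\int_a^be^{-y^2/2}\,dy
\]
uniformly in the regular point $x$, where $A_T(x)=\frac1T\int_0^TS_s(x)\,ds$. The variance $\sigma^2$ is a positive definite quadratic form in $c_f$. Furthermore, $\max_{s\le T}|S_s(x)|\asymp\log T$ for large $T$, uniformly in $x$.
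\item[(iii)] If $c_f\notin E^c$, then $\max_{s\le T}|S_s(x)|=T^{\lambda+o(1)}$, where $\lambda>0$ is the Lyapunov exponent of $c_f$, and there is no temporal DLT along any regular orbit.
\end{enumerate}
\end{thm}

\begin{cor}\label{veech}
On a Veech surface, for Lebesgue almost every direction, a smooth mean zero function with unbounded ergodic integrals either satisfies the temporal CLT with normalization $\sigma\sqrt{\log T}$ along every regular orbit, or has integrals of polynomial size and satisfies no temporal DLT along any regular orbit.
\end{cor}

For the Masur--Veech measures $E^c=0$ by \cite{Fo1}, so no smooth mean zero function has a temporal limit law along any orbit. Many other measures have zero exponents \cite{Fo2,FMZ,Fi,AMY}. For instance, on a cyclic triple cover of a torus branched over three points, the non-trivial eigenspaces of the deck group in $H^1(X;\mathbb C)$ have dimension three, and their Lyapunov spectrum is symmetric. Every non-zero class in $E^c$ occurs in (ii): take $f=\eta(\partial_2)$, where $\eta$ is a closed form in that class vanishing near $\Sigma$. In particular, (ii) describes the diffusion of linear flows on infinite periodic surfaces defined by neutral classes.

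Here is an elementary case. Let $\mathbf i,\mathbf j$ be the usual unit quaternions. For $\alpha,x\in[0,1)$ set $w_k=\mathbf i$ if $x+k\alpha \bmod 1\in[0,\alpha)$, and $w_k=\mathbf j$ otherwise. Consider the deterministic walk
\[
Z_n=w_1+w_1w_2+\dots+w_1w_2\cdots w_n\in\mathbb H=\R^4 .
\]

\begin{cor}\label{quat}
For Lebesgue almost every $\alpha$ there is $\sigma>0$ such that, for every $x$, if $k$ is uniform in $\{1,\dots,n\}$, then
$\big(Z_k-\frac1n\sum_{m\le n}Z_m\big)/(\sigma\sqrt{\log n})$
converges in law to the standard Gaussian vector in $\R^4$.
\end{cor}

What separates Theorem \ref{main} from the negative results of \cite{DS2,FH} is a second moment bound. For $c\in E^c$, let $|c|$ be the distance from $c$ to $E^u$ in the Hodge norm $\|\cdot\|_X$. By work of Filip \cite{Fi}, the cocycle preserves $|\cdot|$. This norm is a priori only measurable in $X$, and we need to compare it with the Hodge norm.

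\begin{thm}\label{L2}
If $E^c\neq0$, the function $\kappa(X)=\max\{\|c\|_X: c\in E^c(X),\ |c|=1\}$ belongs to $L^2(\mu)$.
\end{thm}

We do not know whether Theorem \ref{main} holds in almost every direction on \emph{every} translation surface. Observables with jumps, such as those of \cite{BU,DS2}, lead to cohomology classes of the punctured surface and are not treated here.

\subsection{Proof tools and outline of the paper}\label{s:out}
In Section \ref{s:ren} we model ergodic integrals by sums over a non-homogeneous Markov chain, as is done in \cite{BU} and, for substitutions, in \cite{BBH,PS}. The class $c_f$ is constructed by the correction method of \cite{MMY,Bu}.

Without a bounded type assumption, the summands are not uniformly bounded. The core of the paper is Section \ref{s:mom}, where we show that their sizes form a square integrable stationary sequence. First we prove Theorem \ref{L2}, by showing that a block of the period matrix belongs to the Hardy space $H^2$ of the Teichm\"uller disk. This is inspired by Kotani theory for Schr\"odinger operators \cite{Ko,DeS}. Then we control the effect of thin cylinders, by an electrical network argument and a measure estimate of Dozier \cite{Do}.

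Section \ref{s:clt} contains the CLT for the Markov chain. Theorem \ref{main} and its corollaries are proved in Section \ref{s:proof}.

\section{Renormalization}\label{s:ren}

\subsection{Preliminaries on Teichm\"uller dynamics}
Let $g_t=\left(\begin{smallmatrix}e^t&0\\0&e^{-t}\end{smallmatrix}\right)$ and $h_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, so that $g_{-t}h_s=h_{se^{-2t}}g_{-t}$. For $A\in\SL$ we identify $X$ with $AX$, and their cohomology groups, by the affine map. Then $\|c\|_{AX}\le\|A\|\,\|c\|_X$, and Lyapunov exponents are the growth rates of $\|c\|_{g_tX}$. In particular $E^u(h_sX)=E^u(X)$. For the intersection form, $E^s$ and $E^u$ are isotropic and of equal dimension. The symplectic complement of $E^u$ is $E^c\oplus E^u$, and that of $E^s$ is $E^s\oplus E^c$. Each map $g_t$ with $t\ne0$ is ergodic for $\mu$.

Let $\ell_1(X)$ be the length of a shortest saddle connection, and let $\ell_2(X)$ be the least length of a saddle connection not parallel to it. Equivalently, $\ell_2$ is the least $\ell$ for which there are two non-parallel saddle connections of length at most $\ell$. Both functions change by a factor of at most $\|A\|$ under $A$. We use three known results.

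\begin{enumerate}
\item[(F1)] For $\mu$-a.e.\ $X$ and all $c\in E^c\oplus E^u$, the distance from $c$ to $E^u$ in the norm $\|\cdot\|_{g_tX}$ does not depend on $t$.
\item[(F2)] $\mu(\ell_1<\varepsilon)=O(\varepsilon^2)$ and $\mu(\ell_2<\varepsilon)=O(\varepsilon^4)$.
\item[(F3)] There is $\varepsilon_0>0$ such that $\int F\cdot F\circ h_s\,d\mu=O((1+|s|)^{-\varepsilon_0})$ for each smooth vector $F$ of mean zero in the representation of $\SL$ on $L^2(\mu)$.
\end{enumerate}

Statement (F1) follows from \cite[Lemma 2.1 and Proposition 2.2]{Fi}, which say that the Hodge structure induced on $(E^c\oplus E^u)/E^u$ is $g_t$-invariant. The first bound in (F2) comes from the Siegel--Veech formula \cite{EMa}, and the second is \cite[Theorem 1.1]{Do}. Statement (F3) is the usual consequence of the spectral gap \cite{AG}, which applies to $\mu$ by \cite{EM}.

\subsection{Description of the towers}\label{s:tow}
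We recall the zippered rectangles construction \cite{Ve,Yo}. Assume that $X$ has no vertical or horizontal saddle connection, which is true almost surely. \emph{Mark} one of its finitely many outgoing horizontal separatrices. An initial segment $I$ of this separatrix is \emph{admissible} if its right endpoint is joined to $\Sigma$ by a vertical segment which does not meet $I$ again.

The first return map to an admissible $I$ exchanges $d=2g+\#\Sigma-1$ intervals $I_1,\dots,I_d$, numbered from the left. The surface is the union of $d$ rectangles $R_a$ with bases $I_a$. A \emph{crossing} of $R_a$ is a vertical segment from its bottom to its top. Closing a crossing along $I$ gives a class $\gamma_a\in H_1(X;\mathbb Z)$, and these classes generate homology.

The admissible segments $I'\subset I$ are those produced by Rauzy--Veech induction. Each rectangle $R'_b$ over $I'$ is therefore a stack of \emph{strips}, where a strip of \emph{type} $a$ is a subrectangle of $R_a$ of full height. If the types in the stack are $a^1,\dots,a^m$, then
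\begin{equation}\label{stack}
\gamma'_b=\gamma_{a^1}+\dots+\gamma_{a^m}.
\end{equation}

Take the initial segment of length $e^{-t}$, and record the first intersection with it of every incoming or outgoing vertical separatrix. Cutting at the rightmost of these points gives the longest admissible segment $I(t)$ of length at most $e^{-t}$. Its rectangles are said to be of \emph{time} $t$. They correspond to the rectangles of time $0$ of $g_tX$.

\begin{lem}\label{good}
There are an open set $O$ with $\mu(O)>0$, an integer $L\ge1$ and a constant $K\ge2$ such that the following hold for a.e.\ $X\in O$, every marking and every $c\in H^1(X;\R)$. Here $\gamma_a$ refers to time $0$.
\begin{enumerate}
\item[(P1)] The rectangles of times $0$ and $L$ have width and height in $[K^{-1},K]$.
\item[(P2)] $K^{-1}\|c\|_X\le\max_a|c(\gamma_a)|\le K\|c\|_X$.
\item[(P3)] Every rectangle of time $L$ contains strips of time $0$ of all types. It also contains two strips of type $1$ such that the sum of $c(\gamma_a)$ over the strips from the lower one (included) to the upper one (excluded) has absolute value at least $\|c\|_X/K$.
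\item[(P4)] The integral of the harmonic representative of $c$ along a subsegment of $I(0)$, or of a crossing of time $0$, has absolute value at most $K\|c\|_X$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $X_*$ in the support of $\mu$ with no vertical or horizontal saddle connection. After moving $X_*$ along its $g_t$-orbit, we may assume that the endpoints of the initial segments of lengths $e^{-t}$, $t\in\mathbb Z$, lie on no vertical separatrix. The following choices can be made for all markings at once.

Choose $t_*>0$ with $I(t_*)\subset I_1$. By minimality, for a large integer $L$ every rectangle of time $L$ contains at least two strips of each rectangle of time $t_*$. Every strip of time $t_*$ begins with a strip of time $0$ and type $1$. By \eqref{stack}, the sums in (P3) therefore include the values of $c$ on all the classes of time $t_*$, and these generate homology. So (P1)--(P3) hold at $X_*$ for some $K$.

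The decompositions of times $0$ and $L$ are determined by finitely many transverse intersections. They keep the same combinatorics, and vary continuously, in a small relatively compact neighborhood $O$ of $X_*$. Finally, (P4) follows from compactness after increasing $K$.
\end{proof}

Let $\Omega$ be the set of marked surfaces over $O$, and let $\nu$ be the normalized lift of $\mu$. The first return map $\cR$ of $g_L$ to $\Omega$ is invertible and preserves $\nu$. Write $\cR^nX=g_{t_n}X$. Then $t_0=0$ and $t_{n+1}-t_n\ge L$. Almost surely,
\begin{equation}\label{times}
t_n/n\to\bar t:=L/\mu(O),\qquad t_{n+1}-t_n=o(|n|)\qquad(n\to\pm\infty).
\end{equation}
Applying $g_t$ only rescales the time of the vertical flow. So it suffices to prove Theorem \ref{main} for $\nu$-a.e.\ $X\in\Omega$.

Objects of time $t_n$ are said to be of \emph{level} $n$, and are denoted by $I^{(n)}$, $R^{(n)}_a$, $\gamma_a^{(n)}$ and $\|\cdot\|_n$. Rectangles of level $n$ have height within a factor $K$ of $e^{t_n}$, and width within a factor $K$ of $e^{-t_n}$.

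A finite regular orbit segment can be moved slightly sideways, with an arbitrarily small change in its ergodic integrals. Since our estimates are uniform, we may assume that orbit segments avoid the vertical sides of all rectangles.

Crossings of different levels are nested. Hence every orbit segment is the union of the maximal crossings it contains and of at most two end pieces of length at most $K$. We call this its \emph{canonical decomposition}. The part of the segment not covered by crossings of level $m+1$ has length at most $2Ke^{t_{m+1}}$. Consequently,
\begin{equation}\label{dec}
\text{the pieces of level $m$ have total length}\le2Ke^{t_{m+1}}\text{ and number}\le2K^2e^{t_{m+1}-t_m}.
\end{equation}

\subsection{Return times}
The next lemma uses a standard horocycle averaging argument for multiple mixing; compare \cite{BEG}.

\begin{lem}\label{return}
Let $O'$ be open with $\mu(O')>0$. Then $r_{O'}(X)=\min\{k\ge0:g_{-kL}X\in O'\}$ has finite moments of all orders.
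\end{lem}

\begin{proof}
Convolve the indicator of a small subset of $O'$ of positive measure with a smooth probability density supported near the identity of $\SL$, and subtract the result from $1$. This gives a smooth vector $F$ with $0\le F\le1$, $F=1$ outside $O'$, $\theta_0:=\int F\,d\mu<1$ and $|F\circ h_s-F|\le C|s|$.

For $\tau\ge1$ put $\Psi=\prod_{i=1}^mF\circ g_{-i\tau}$ and $p_m=\int F\Psi\,d\mu$. We have $|\Psi\circ h_s-\Psi|\le C|s|e^{-2\tau}$, with $C$ independent of $m$. By invariance of $\mu$ and (F3), for some $\varepsilon>0$,
\[
p_m=\int\Big(e^{-\tau}\int_0^{e^\tau}F\circ h_s\,ds\Big)\Psi\,d\mu+O(e^{-\tau})\le\theta_0p_{m-1}+Ce^{-\varepsilon\tau}.
\]
Thus $p_m\le\theta_0^m+C'e^{-\varepsilon\tau}$. Taking $\tau=mL$, we get $\mu(r_{O'}>m^2)\le\theta_0^m+C'e^{-\varepsilon m}$.
\end{proof}

\subsection{The Markov chain modeling towers}
Fix $X\in\Omega$. We write $\PP$ for the area measure on $X$, and $\EE$ for the corresponding expectation. For $x\in X$, let $a_n(x)$ be the index of the rectangle of level $n$ containing $x$. Let $e_n(x)=(a_{n+1}(x),j)$ if $x$ lies in the $j$-th strip of level $n$ of $R^{(n+1)}_{a_{n+1}(x)}$. Note that $e_n$ determines $a_n$.

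Inside $R_a^{(n)}$, the variables $(e_k)_{k<n}$ depend only on the vertical coordinate, and $(e_k)_{k\ge n}$ only on the horizontal one. This has two consequences.
\begin{enumerate}
\item[(M1)] Given $a_n$, the sequences $(e_k)_{k<n}$ and $(e_k)_{k\ge n}$ are independent.
\item[(M2)] The law of $(e_k)_{k<n}$ under normalized length on any crossing of $R_a^{(n)}$ equals its law under $\PP(\,\cdot\mid a_n=a)$.
\end{enumerate}
Prescribing compatible values of $e_0,\dots,e_{n-1}$ determines a rectangle with the width of $R^{(n)}_{a_n}$ and the height of $R^{(0)}_{a_0}$. This gives a third property.
\begin{enumerate}
\item[(M3)] Given $a_0,\dots,a_n$, the variables $e_0,\dots,e_{n-1}$ are independent, and $e_k$ is uniform among the strips of type $a_k$ in $R^{(k+1)}_{a_{k+1}}$.
\end{enumerate}

A rectangle of level $n+1$ is a stack of strips of time $t_n+L$. So (P1) and (P3) give
\begin{equation}\label{doeblin}
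\PP(a_n=a\mid a_{n+1}=b)\ge K^{-2}\qquad\text{for all }a,b.
\end{equation}
Read downwards, $(a_n)$ is thus a Markov chain with contraction coefficients at most $\theta:=1-K^{-2}$. By (M1), for $j\le m$,
\begin{equation}\label{mix}
|\PP(B\mid A)-\PP(B)|\le\theta^{m-j}\qquad\text{if }A\in\sigma(e_k:k\ge m),\quad B\in\sigma(a_j,\ e_k:k<j).
\end{equation}

\subsection{The class of an observable}
In this section, constants may depend on $X$ and $f$.

\begin{prop}\label{reduce}
For a.e.\ $X\in\Omega$ and every smooth $f$ there is $c\in E^c\oplus E^u$ satisfying \eqref{class}. Moreover, for all $n$,
\begin{equation}\label{mean}
\sum_a|I^{(n)}_a|\,c(\gamma_a^{(n)})=\int_Xf .
\end{equation}
\end{prop}

\begin{proof}
The function $\partial_1f$ has mean zero by Stokes' theorem, because $f$ is bounded. Its average over a crossing of $R_a^{(m)}$ differs from its average over $R_a^{(m)}$ by $O(e^{-m})$. By (M2) and \eqref{mix}, a crossing of level $n\ge m$ spends the proportion $\PP(a_m=a)+O(\theta^{n-m})$ of its time in $R^{(m)}_a$. Taking $m=\lfloor n/2\rfloor$, we see that the average of $\partial_1f$ over any crossing of level $n$ is $O(e^{-2\varepsilon n})$, for some $\varepsilon>0$. Hence the integrals of $f$ along two crossings of $R_a^{(n)}$, its vertical sides included, differ by $O(e^{-2\varepsilon n})$.

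The rectangles of level $n$ are the faces of a cell decomposition of $X$ with a bounded number of cells. We have just shown that the cochain which assigns to each edge the integral of $f\,dx_2$ has coboundary $O(e^{-2\varepsilon n})$. There are only finitely many possible coboundary matrices, so this cochain is within $O(e^{-2\varepsilon n})$ of a cocycle. Let $c_n\in H^1(X;\R)$ be the class of this cocycle. Since $\gamma_a^{(n)}$ is represented by the left side of $R^{(n)}_a$ and a part of $I^{(n)}$, every crossing $\gamma$ of $R_a^{(n)}$ satisfies
\begin{equation}\label{cn}
\int_\gamma f\,dx_2=c_n(\gamma^{(n)}_a)+O(e^{-2\varepsilon n}).
\end{equation}
By \eqref{times}, a crossing of level $n$ consists of $e^{o(n)}$ crossings of level $n-1$. So \eqref{stack}, \eqref{cn} and (P2) show that $\Delta_n=c_n-c_{n-1}$ satisfies $\|\Delta_n\|_n=O(e^{-\varepsilon n})$. Here we set $c_{-1}=0$.

Write $\Delta_n=\Delta_n^s+\Delta_n^{cu}$ according to $E^s\oplus(E^c\oplus E^u)$. By Oseledets' theorem there is $\lambda_0>0$ such that, for every $\delta>0$,
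\[
\|\Delta_n^{cu}\|_m\le C_\delta e^{\delta n}\|\Delta_n\|_n\quad(0\le m\le n),\qquad
\|\Delta_n^s\|_m\le C_\delta e^{\delta n-\lambda_0(m-n)}\|\Delta_n\|_n\quad(m\ge n).
\]
Therefore $c=\sum_n\Delta_n^{cu}$ converges, and
\[
\|c_m-c\|_m\le\sum_{n\le m}\|\Delta_n^s\|_m+\sum_{n>m}\|\Delta_n^{cu}\|_m
\]
is exponentially small in $m$. Thus \eqref{cn} holds with $c$ in place of $c_n$, still with an exponentially small error. Sum this over the canonical decomposition of an orbit segment. By \eqref{times} and \eqref{dec} the total error is bounded, which proves \eqref{class}.

The left side of \eqref{mean} does not depend on $n$, by \eqref{stack} and because $I_a^{(n)}$ is partitioned by the bases of the strips of type $a$. It tends to $\int_Xf$ by the estimate just proved.
\end{proof}

\subsection{The functions over the Markov chain}
Let $c\in H^1(X;\R)$. If $e_n(x)=(b,j)$ and the strips of $R_b^{(n+1)}$ have types $a^1,a^2,\dots$, set
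\[
\xi_n(x)=\sum_{i<j}c(\gamma^{(n)}_{a^i}),\qquad W_n=\sum_{k=0}^{n-1}\xi_k .
\]
By \eqref{stack}, $W_n(x)$ is the sum of the values $c(\gamma^{(0)}_a)$ over the strips of level $0$ which lie below $x$ in its rectangle of level $n$. Suppose that $f$ and $c$ satisfy \eqref{class}. A segment of length $s<e^{t_n}/K$ meets $I^{(n)}$ at most once, so
\begin{equation}\label{model}
S_s(x)=W_n(\phi_sx)-W_n(x)+O(1+\|c\|_n)\qquad(0\le s<e^{t_n}/K).
\end{equation}

\section{Second moment estimates}\label{s:mom}

In this section and the next we assume $E^c\ne0$. Our goal is Proposition \ref{M}, which bounds the functions $\xi_n$ for neutral classes.

\subsection{The Hodge norm on the neutral bundle}
Since $h_s$ preserves $\mu$, the following statement implies Theorem \ref{L2}.

\begin{prop}\label{hardy}
There is $C$, depending only on $g$, such that $\int_{-1}^1\kappa(h_sX)^2\,ds\le C$ for $\mu$-a.e.\ $X$.
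\end{prop}

\begin{proof}
Fix $X$ which satisfies (F1) and such that $h_sX$ is Oseledets generic for a.e.\ $s$. Put $U=E^u(X)$ and $l=\dim U$. Choose a Hodge orthonormal basis $f_1,\dots,f_g$ of a Lagrangian subspace, such that $f_1,\dots,f_l$ span $U$. Let $v_j=-{*f_j}$, where $*$ is the Hodge star of $X$. Then $(v_j,f_j)$ is an orthonormal symplectic basis. We write $(a,b)$ for the class $\sum a_jv_j+\sum b_jf_j$.

For $z$ in the upper half plane, let $X_z$ be the Riemann surface on which $dx_1+z\,dx_2$ is holomorphic. The surface $g_th_sX$ corresponds to $z=s+ie^{-2t}$. We have
\[
H^{1,0}(X_z)=\{(w,\Pi(z)w):w\in\mathbb C^g\},
\]
where the period matrix $\Pi=P+iQ$ is symmetric and holomorphic in $z$, with $Q>0$ and $\Pi(i)=i\,\mathrm{Id}$. The Hodge norm of a real class is
\begin{equation}\label{hodge}
\|(a,b)\|_z^2=a\cdot Qa+(b-Pa)\cdot Q^{-1}(b-Pa).
\end{equation}
We split vectors as $a=(a',a'')$ with $a'\in\R^l$, and matrices into the corresponding blocks. Then $U=\{a=0,\ b''=0\}$, and its symplectic complement is $\{a'=0\}$. Norms of blocks are Hilbert--Schmidt norms.

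\emph{Step 1: $\Pi_{22}$ is constant.} If $a'=0$, minimizing \eqref{hodge} over $b'$ shows that the squared distance from $(a,b)$ to $U$ at $z$ is
\[
a''\cdot Q_{22}a''+(b''-P_{22}a'')\cdot Q_{22}^{-1}(b''-P_{22}a'').
\]
This quadratic form determines $\Pi_{22}(z)$. By (F1) it is constant on the imaginary axis. Since $\Pi_{22}$ is holomorphic, $\Pi_{22}\equiv i\,\mathrm{Id}$. In particular, the squared distance equals $|a''|^2+|b''|^2$ for every $z$.

\emph{Step 2: $\Pi_{12}$ is in the Hardy space.} From $Q>0$ and $Q_{22}=\mathrm{Id}$ we get $Q_{12}Q_{21}\le Q_{11}$. Hence
\[
\|\Pi_{12}\|^2=2\|Q_{12}\|^2+\operatorname{Re}\tr(\Pi_{12}\Pi_{21})\le2\tr Q_{11}+\operatorname{Re}\tr(\Pi_{12}\Pi_{21}).
\]
The right side is a non-negative harmonic function, equal to $2l$ at $z=i$. As $Q>0$, the matrix $\Pi$ has a finite vertical limit $\Pi(s)$ at a.e.\ $s\in\R$. The Poisson representation of non-negative harmonic functions gives
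\begin{equation}\label{H2}
\int_\R\|\Pi_{12}(s)\|^2\frac{ds}{\pi(1+s^2)}\le2l .
\end{equation}

\emph{Step 3: the neutral space.} Take $s$ such that $\Pi(s)$ exists and $h_sX$ is generic. For $(n,m)\in E^s(h_sX)$, the norm \eqref{hodge} tends to zero as $z\to s$ vertically. Since $Q(z)$ stays bounded, this forces $Q(s)n=0$ and $m=P(s)n$. In particular $n''=-Q_{21}(s)n'$. As $\dim E^s=l$, we conclude that
\[
E^s(h_sX)=\{(n,P(s)n):\ n'\in\R^l,\ n''=-Q_{21}(s)n'\}.
\]
A class $c=(a,b)\in E^c(h_sX)$ is symplectically orthogonal to this space and to $E^u(h_sX)=U$. Using $P_{22}=0$, these conditions read
\[
a'=0,\qquad b'=P_{12}(s)a''+Q_{12}(s)b''.
\]
By Step 1, the norm $|c|$ at $h_sX$ satisfies $|c|^2=|a''|^2+|b''|^2$. Therefore
\[
\|c\|^2_{h_sX}\le\|h_s\|^2\,\|c\|_X^2\le\|h_s\|^2\big(1+\|\Pi_{12}(s)\|^2\big)|c|^2,
\]
and \eqref{H2} completes the proof.
\end{proof}

\subsection{The variation of harmonic representatives}
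Define
\[
G(X)=\log\big(2+1/\ell_1(X)\big)+1/\ell_2(X).
\]
By (F2), $G\in L^3(\mu)$. It is essential below that $\ell_1$ appears only under the logarithm, since $1/\ell_1$ is not square integrable.

\begin{lem}\label{osc}
Let $c\in H^1(X;\R)$, let $\eta$ and $\eta'$ be its harmonic representatives on $X$ and $g_1X$, and write $\eta'-\eta=du$ with $u$ continuous on $X$. Then $\max u-\min u\le C\,G(X)\|c\|_X$, where $C$ depends only on $g$.
\end{lem}

\begin{proof}
Assume $\|c\|_X=1$, so that $\|c\|_{g_1X}\le e$. Lengths are measured on $X$.

\emph{Step 1: disks and cones.} The local primitives of $\eta$ and $\eta'$ are harmonic on $X$ and $g_1X$ respectively, and have bounded Dirichlet integral. The map $g_1$ distorts lengths by a factor of at most $e$. By the interior estimates for harmonic functions, if the flat disk $D(x,r)$ is embedded in $X\setminus\Sigma$, then $u$ has oscillation $O(1)$ on $D(x,r/2)$.

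The ball of radius $\ell_1/2$ about a zero is an embedded cone, which is conformally a disk. The same holds on $g_1X$ with the radius $\ell_1/(2e)$. So $u$ also has oscillation $O(1)$ on the ball of radius $\ell_1/30$ about each zero.

\emph{Step 2: away from long cylinders.} Call a maximal flat cylinder of circumference $w$ and height $H$ \emph{long} if $H>18w$. Its \emph{middle} is the subcylinder obtained by removing a collar of height $9w$ at both ends. If two non-parallel cylinders meet, the circumference of each is at least the height of the other. So long cylinders are disjoint, and there are at most $3g-3$ of them.

Let $\rho=\rho(x)$ be the distance from $x$ to $\Sigma$, and let $\iota:D(0,\rho)\to X$ be the flat immersion with $\iota(0)=x$. Suppose that $\iota$ identifies two points of $D(0,\rho/20)$, with difference $v$. Then $\iota(y+v)=\iota(y)$ wherever both sides are defined. So $x$ lies in a cylinder of circumference less than $\rho/10$, at height more than $0.9\rho$ from both of its ends. That is, $x$ is interior to the middle of a long cylinder.

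Let $Y$ be the set of points with $\rho\ge\ell_1/30$ which are not interior to any middle. For $x\in Y$ the disk $D(x,\rho/20)$ is embedded, and so $\rho<12$ because the area is one. The $3r$-neighborhood of $\Sigma$ has area $O(r^2)$. Hence a maximal $r/40$-separated subset of $Y\cap\{r\le\rho<2r\}$ has $O(1)$ points. Summing over dyadic $r$ and using Step 1, we cover the complement of the interiors of the middles by $O(\log(2+1/\ell_1))$ sets, on each of which $u$ has oscillation $O(1)$.

\emph{Step 3: one long cylinder.} Use oriented orthonormal coordinates $(y_1,y_2)\in\R/w\mathbb Z\times(0,H)$. The average of a harmonic form over the translations in $y_1$ has constant coefficients. Therefore
\[
\eta=\alpha\,dy_1+\beta\,dy_2+dF,\qquad\eta'=\alpha\,dy_1+\beta'\,dy_2+dF',
\]
where $F$ and $F'$ are harmonic on $X$ and $g_1X$ respectively, and have mean zero on each circle $\{y_2=\text{const}\}$. The coefficient $\alpha$ is common because the periods agree.

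Both decompositions are orthogonal, each in its own metric. So $F$ and $F'$ have bounded Dirichlet integrals, and $|\beta|+|\beta'|=O((wH)^{-1/2})$. By Wirtinger's inequality on the circles, $F$ and $F'$ have $L^2$ norm $O(w)$. By the mean value property they are $O(1)$ on the middle. Thus, on the middle,
\begin{equation}\label{lin}
u=\text{const}+(\beta'-\beta)y_2+O(1),
\end{equation}
and $|\beta'-\beta|H=O(\sqrt{H/w})=O(1/w)$ because $wH\le1$.

Fix a shortest saddle connection. A cylinder which is not parallel to it has $w\ge\ell_2$. Let $C_1,\dots,C_m$ be the long cylinders which are parallel to it, and let $X'$ be the complement of the interiors of their middles. We have shown that $u(X')\subset\R$ has Lebesgue measure $O(G)$. Hence $u$ has oscillation $O(G)$ on each connected component of $X'$.

\emph{Step 4: the parallel cylinders.} Choose coordinates on $C_1,\dots,C_m$ with parallel axes, and put $J_i=(\beta_i'-\beta_i)w_i$. Let $*'$ be the Hodge star of $g_1X$. The constants $p=(*'dy_1)(\partial_{y_1})$ and $q=(*'dy_2)(\partial_{y_1})\neq0$ do not depend on $i$. The periods of $\eta$, $*\eta$ and $*'\eta'$ around $C_i$ are $\alpha_iw_i$, $-\beta_iw_i$ and $(p\alpha_i+q\beta_i')w_i$. So $J_i$ is the period around $C_i$ of the closed form
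\[
q^{-1}(*'\eta'-p\,\eta)+{*\eta}.
\]

Consider the graph whose vertices are the components of $X'$ and whose edges are the middles of the $C_i$, oriented by increasing $y_2$. By Stokes' theorem, the currents $J_i$ satisfy Kirchhoff's law at every vertex. Thus each edge with $J_i\ne0$ lies on a simple cycle which follows the direction of the current on all of its edges.

Travel once around this cycle. By \eqref{lin}, across the $j$-th middle $u$ increases by $|\beta_j'-\beta_j|(H_j-18w_j)+O(1)$. Within each component of $X'$ it changes by $O(G)$. The total change is zero, and the cycle has at most $3g-3$ edges. Hence $|\beta_i'-\beta_i|(H_i-18w_i)=O(G)$ for every $i$. It follows that the interval $u(X)$ has length $O(G)$.
\end{proof}

\subsection{Square integrability of the increments}
For $X\in\Omega$, let $M(X)$ be the maximum of $\|c\|_X+\sup|\xi_0|$ over $c\in E^c$ with $|c|=1$.

\begin{prop}\label{M}
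$M\in L^2(\nu)$.
\end{prop}

\begin{proof}
Let $|c|=1$. Let $\eta_j$ be the harmonic representative of $c$ on $g_jX$, and write $\eta_{j+1}-\eta_j=du_j$. A value of $\xi_0$ is the integral of $\eta_0$ over a loop formed by a part $\gamma$ of a crossing of level $1$ and a part of $I^{(0)}$. Along $\gamma$ we write $\eta_0=\eta_{t_1}-\sum_{j<t_1}du_j$. By (P4), Lemma \ref{osc} and (F1),
\[
M(X)\le C\kappa(X)+C\kappa(\cR X)+CN(X),\qquad N(X)=\sum_{0\le k<t_1/L}(G\kappa)(g_{kL}X).
\]
Here we used that $G\kappa$ changes by a bounded factor in time $L$. The first two terms are in $L^2(\nu)$ by Theorem \ref{L2}.

For $0\le k<t_1/L$ we have $r_O(g_{kL}X)=k$. The Cauchy--Schwarz inequality with weights $(1+k)^2$ and Kac's formula give
\[
\int_ON^2\,d\mu\le2\int(1+r_O)^2G^2\kappa^2\,d\mu .
\]
Choose an open set $O'$ of positive measure and $\delta\in(0,1)$ such that $h_sO'\subset O$ for $|s|\le\delta$. For these $s$, the relation $g_{-t}h_s=h_{se^{-2t}}g_{-t}$ gives $r_O(h_sX)\le r_{O'}(X)$. Also $G(h_sX)\le CG(X)$. Averaging over $|s|\le\delta$ and applying Proposition \ref{hardy}, we obtain
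\[
\int(1+r_O)^2G^2\kappa^2\,d\mu\le\frac{C}{\delta}\int(1+r_{O'})^2G^2\Big(\int_{-\delta}^{\delta}\kappa^2\circ h_s\,ds\Big)d\mu\le C'\int(1+r_{O'})^2G^2\,d\mu .
\]
This is finite by H\"older's inequality, since $G\in L^3(\mu)$ and $r_{O'}\in L^6(\mu)$ by Lemma \ref{return}.
\end{proof}

\section{The CLT for the Markov chain}\label{s:clt}

Put $M_n=M(\cR^nX)$ and $M_n^*=\max_{0\le k\le n}M_k$. For $c\in E^c$, (F1) shows that $|\xi_n|$ and $\|c\|_n$ are at most $M_n|c|$. By Proposition \ref{M} and the ergodic theorem, almost surely
\begin{equation}\label{max}
M_n^*=o(\sqrt n),\qquad\sum_{k=0}^nM_k=O(n).
\end{equation}
For $j<m$, inequality \eqref{mix} gives
\begin{equation}\label{cov}
|\EE(\xi_j\mid a_m)-\EE\xi_j|\le2\theta^{m-j-1}M_j|c|,\qquad|\Cov(\xi_j,\xi_m)|\le2\theta^{m-j-1}M_jM_m|c|^2.
\end{equation}

\subsection{Growth of the variance}

\begin{prop}\label{var}
For a.e.\ $X\in\Omega$ there is a positive definite quadratic form $V$ on $E^c$ such that $\Var(W_n)/n\to V(c)$ for all $c\in E^c$.
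\end{prop}

\begin{proof}
Consider the quadratic form $B_X(c)=\Var\xi_0+2\sum_{m\ge1}\Cov(\xi_0,\xi_m)$ on $E^c(X)$. By \eqref{cov} and Proposition \ref{M}, its norm with respect to $|\cdot|$ is $\nu$-integrable. Moreover,
\[
\Big|\Var W_n-\sum_{j=0}^{n-1}B_{\cR^jX}(c)\Big|\le |c|^2D(\cR^nX),\qquad D=4\sum_{j<0\le m}\theta^{m-j-1}M_jM_m .
\]
Since $D\in L^1(\nu)$, the right side is almost surely $o(n)$.

Choose measurably an orthonormal basis of $(E^c,|\cdot|)$. By (F1) the cocycle then takes values in an orthogonal group. The corresponding skew product over $\cR$ preserves the product of $\nu$ and Haar measure. Apply the ergodic theorem to the matrix function $(X,A)\mapsto A^{\mathsf T}B_XA$. Its averages converge for a.e.\ $(X,A)$, and their convergence does not depend on $A$. So $\frac1n\sum_{j<n}B_{\cR^jX}(c)$ converges for a.e.\ $X$ and all $c$.

For positivity, (M3) gives
\[
\Var W_n\ge\EE\Var(W_n\mid a_0,\dots,a_n)=\sum_{k<n}\EE\Var(\xi_k\mid a_k,a_{k+1}).
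\]
By \eqref{doeblin}, $\PP(a_k=1)\ge K^{-2}$. Given $a_k=1$ and $a_{k+1}=b$, the variable $e_k$ is uniform among the strips of type $1$ in $R_b^{(k+1)}$. Group these according to the strip of time $t_k+L$ which contains them. By (P1), each group has at most $K^2$ elements. By (P3), it has two elements on which the values of $\xi_k$ differ by at least $\|c\|_k/K\ge|c|/K$. So the variance within each group is at least $|c|^2/(2K^4)$, and $V(c)\ge|c|^2/(2K^6)$.
\end{proof}

\subsection{Convergence to the Gaussian law}
As in \cite{BU}, we use the following case of Utev's theorem \cite{Ut}.

\begin{thm}\label{utev}
Let $Y_{n,1},\dots,Y_{n,n}$ be an array of centered random variables, with row sums of variance $s_n^2>0$. Suppose that there is a sequence $\varphi(k)\to0$ such that $|\PP(B\mid A)-\PP(B)|\le\varphi(k)$ for all $n,j,k$, all $A\in\sigma(Y_{n,i}:i\le j)$ of positive probability, and all $B\in\sigma(Y_{n,i}:i\ge j+k)$. If $\max_i\|Y_{n,i}\|_\infty=o(s_n)$, then $s_n^{-1}\sum_iY_{n,i}$ converges in law to $\mathcal N(0,1)$.
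\end{thm}

\begin{cor}\label{clt}
For a.e.\ $X\in\Omega$, every non-zero $c\in E^c$ and every index $a$, the law of $(W_n-\EE W_n)/\sqrt n$ under $\PP(\,\cdot\mid a_n=a)$ converges to $\mathcal N(0,V(c))$.
\end{cor}

\begin{proof}
By \eqref{mix}, \eqref{max} and Proposition \ref{var}, Theorem \ref{utev} applies to $Y_{n,i}=\xi_{n-i}-\EE\xi_{n-i}$. This gives convergence under $\PP$. For fixed $r$ we have $W_n-W_{n-r}=o(\sqrt n)$ uniformly. By \eqref{mix}, conditioning on $a_n$ changes the law of $W_{n-r}$ by at most $\theta^r$ in total variation. Let $n\to\infty$ and then $r\to\infty$.
\end{proof}

\section{Proof of the temporal limit theorems}\label{s:proof}

Fix $X\in\Omega$ for which all the preceding almost sure statements hold. Let $f$ be smooth of mean zero, and let $c\in E^c\oplus E^u$ be given by Proposition \ref{reduce}. Part (i) of Theorem \ref{main} is immediate from \eqref{class}. Constants below may depend on $X$ and $f$, but not on $x$ or $T$.

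\subsection{Neutral classes: proof of Theorem \ref{main}(ii)}\label{s:ii}
Let $c\in E^c\setminus\{0\}$. For large $T$ define $n$ by
\[
e^{t_{n-1}}/K\le T<e^{t_n}/K .
\]
Then $n\sim(\log T)/\bar t$. By \eqref{model} and \eqref{max},
\begin{equation}\label{SW}
S_s(x)=W_n(\phi_sx)-W_n(x)+o(\sqrt n)\qquad(0\le s\le T).
\end{equation}
Take the canonical decomposition of the orbit segment. Its crossings have levels $m<n$. By \eqref{dec}, those of level $m$ occupy a proportion $O(e^{-(n-m)})$ of the segment. The end pieces occupy a proportion $O(e^{-n})$. For every $0\le m\le n$,
\begin{equation}\label{nm}
W_n-\EE W_n=W_m-\EE W_m+O\big((n-m)M_n^*\big).
\end{equation}

Fix $r\ge1$. By (M2), Corollary \ref{clt} and \eqref{nm}, the law of $(W_n-\EE W_n)/\sqrt n$ along a crossing of level $n-r$ tends to $\mathcal N(0,V(c))$, uniformly over all such crossings. The pieces of levels below $n-r$ have total proportion $O(e^{-r})$. Hence the same convergence holds along the whole segment.

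Next we identify the centering. By (M2), \eqref{cov} and \eqref{nm}, the average of $W_n-\EE W_n$ over a crossing of level $m$ is $O((n-m)M_n^*)$. On the end pieces this function is $O(nM_n^*)$. Summing with the proportions above, its average over the segment is $O(M_n^*)=o(\sqrt n)$. By \eqref{SW},
\[
S_s(x)-A_T(x)=W_n(\phi_sx)-\EE W_n+o(\sqrt n).
\]
This proves the temporal CLT, uniformly in $x$, with $\sigma^2=V(c)/\bar t$.

By \eqref{max} and \eqref{SW}, $\max_{s\le T}|S_s(x)|=O(n)$. Conversely, for a fixed large $r$ the segment contains a crossing of level $m=n-r$. Along it, every compatible sequence $e_0,\dots,e_{m-1}$ with the given $a_m$ occurs. Prescribe $a_0=\dots=a_{m-1}=1$. By (P3), each $e_k$ can then be chosen, independently of the others, in two ways for which the values of $\xi_k$ differ by at least $|c|/K$. So $W_m$ has oscillation at least $m|c|/K$ along the crossing. Since $S_0(x)=0$, we conclude that $\max_{s\le T}|S_s(x)|\asymp\log T$. \qed

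\subsection{Positive exponents: proof of Theorem \ref{main}(iii)}
Let $c\notin E^c$, so that $\|c\|_n=e^{(\lambda+o(1))t_n}$ with $\lambda>0$. By \eqref{class}, \eqref{dec} and (P2), for every regular $y$,
\begin{equation}\label{upper}
|S_T(y)|\le C+C\sum_{k\ge0:\ e^{t_k}\le KT}e^{t_{k+1}-t_k}\|c\|_k .
\end{equation}
By \eqref{mean}, (P1) and (P2), for every $n$ there are indices $a,a'$ with
\begin{equation}\label{signs}
c(\gamma_a^{(n)})\ge\frac{\|c\|_n}{dK^3},\qquad c(\gamma_{a'}^{(n)})\le-\frac{\|c\|_n}{dK^3}.
\end{equation}
A segment of length $3Ke^{t_{n+1}}$ contains a crossing of level $n+1$, and hence crossings of all rectangles of level $n$. Together with \eqref{times}, these facts give $\max_{s\le T}|S_s(x)|=T^{\lambda+o(1)}$.

We now construct a scaling limit. Let $\delta$ be half of the smallest positive exponent. By Oseledets' theorem and \eqref{times}, for a.e.\ $Y\in\Omega$ there is a least constant $C(Y)<\infty$ such that, with $t_k=t_k(Y)$,
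\[
e^{t_{k+1}-t_k}\|v\|_{g_{t_k}Y}\le C(Y)e^{\delta t_k}\|v\|_Y\qquad(k\le0,\ v\in E^u(Y)).
\]
By Poincar\'e recurrence, we may assume that $C(\cR^nX)$ is bounded for $n$ in an infinite set $\mathcal S\subset\mathbb N$. The ratio of $\|c\|_k$ to the norm of the unstable component of $c$ tends to $1$. Therefore
\begin{equation}\label{pesin}
e^{t_{k+1}-t_k}\|c\|_k\le C_1e^{-\delta(t_n-t_k)}\|c\|_n\qquad(n\in\mathcal S,\ 0\le k\le n).
\end{equation}
In particular $e^{t_{n+1}-t_n}\le C_1$ for $n\in\mathcal S$.

Fix a regular point $x$, put $\tau_0=3KC_1$, and define
\[
\Phi_n(\tau)=S_{\tau e^{t_n}}(x)/\|c\|_n\qquad(0\le\tau\le\tau_0,\ n\in\mathcal S).
\]
By \eqref{upper} and \eqref{pesin}, $|\Phi_n(\tau)-\Phi_n(\tau')|\le C|\tau-\tau'|^\delta+o(1)$ whenever $|\tau-\tau'|\le1/K$. So a subsequence converges uniformly to a continuous function $\Phi$. By \eqref{signs}, $\Phi$ has both positive and negative increments. Thus $\Phi$ is not monotone, and there is $\tau_1\in(0,\tau_0)$ such that $\Phi(\tau_1)$ is interior to the interval $\Phi([0,\tau_1])$.

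Let $\pi_\tau$ be the image under $\Phi$ of the uniform distribution on $[0,\tau]$. Its support is $\Phi([0,\tau])$. Along our subsequence, $\pi_\tau$ is the limit law of $S_s(x)/\|c\|_n$ for $s$ uniform in $[0,\tau e^{t_n}]$.

Suppose that a temporal DLT holds along the orbit of $x$. By the convergence of types theorem, the laws $\pi_\tau$ with $\tau_1\le\tau\le\tau_0$ are images of one another under increasing affine maps. For $\tau$ slightly larger than $\tau_1$ they have the same compact support, so $\pi_\tau=\pi_{\tau_1}$. It follows that the image under $\Phi$ of the uniform distribution on $[\tau_1,\tau]$ is also $\pi_{\tau_1}$. Letting $\tau\downarrow\tau_1$, we find that $\pi_{\tau_1}$ is a Dirac mass. This is a contradiction, since its support has non-empty interior. \qed

\smallskip
It remains to check that $c_f$ is unique. Every non-zero class in $E^c\oplus E^u$ is unbounded on the loops $\gamma_{x,T}$. Outside $E^c$ this follows from (P2), and in $E^c$ from the last paragraph of Section \ref{s:ii}. This completes the proof of Theorem \ref{main}.

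\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{veech}]
Apply Theorem \ref{main} to the Haar measure on the closed $\SL$-orbit of the surface. Every matrix in $\SL$ is the product of a lower triangular matrix with positive diagonal and a rotation. The lower triangular factor only rescales the time of the vertical flow, and it preserves the class of smooth functions. The claim follows from Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quat}]
Glue eight unit squares, labeled by the quaternion group $Q_8$, so that the right and top neighbors of the square $q$ are $q\mathbf i$ and $q\mathbf j$. The result is the square-tiled surface $X$ known as the Eierlegende Wollmilchsau. The group $Q_8$ acts on it by translations, through left multiplication of the labels. By \cite{Fo2}, on the orbit of $X$ the space $E^c$ is the whole symplectic complement of the span of $dx_1$ and $dx_2$.

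On the dual cell decomposition, assign the value $qw\in\mathbb H$ to the edge from $q$ to $qw$, for $w\in\{\mathbf i,\mathbf j\}$. The boundary of each dual face follows the commutator of $\mathbf i$ and $\mathbf j$ twice. This commutator equals $-1$, so the two halves cancel. We obtain an equivariant class $c\in H^1(X;\mathbb H)$. It is non-zero, since its value on the loop $\mathbf{iijj}$ based at the square $1$ is $\mathbf i-\mathbf j$.

As $Q_8$ acts irreducibly on $\mathbb H$, we have $\ell\circ c\ne0$ for every non-zero real linear functional $\ell$. This class is odd under $-1\in Q_8$, while $dx_1$ and $dx_2$ are even, so it lies in $E^c$. Represent it by a closed form vanishing near $\Sigma$. Contracting this form with the velocity of a linear flow gives a smooth function of mean zero. As in the previous proof, Theorem \ref{main}(ii) applies to it in almost every direction, simultaneously for all $\ell$.

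Now take the flow with velocity $(\alpha,1-\alpha)$, started at the point $(x,1-x)$ of the square $1$. At time $k$ it is on the antidiagonal of the square $w_1\cdots w_k$. Hence $Z_k=c(\gamma_{x,k})+O(1)$. By the Cram\'er--Wold device we obtain a non-degenerate Gaussian limit in $\R^4$, uniformly over regular starting points. The limit does not depend on the starting square, so its covariance is $Q_8$-invariant, and therefore scalar. Finally, $w_1,\dots,w_n$ do not change when $x$ is moved slightly to the right. So the uniform convergence extends to every $x$.
\end{proof}

\end{document}
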